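\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\id}[1]{\langle #1\rangle}
\newcommand{\K}{\mathbb K}
\newcommand{\e}{\epsilon}
\allowdisplaybreaks

\title{Finite nuclear dimension is a comparison property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the separable $C^*$-algebras of finite nuclear dimension. They are the nuclear $C^*$-algebras for which there is a constant $\alpha$ such that $a\precsim b$ whenever the rank of $b$ is at least $\alpha$ times the rank of $a$ under every extended trace. No simplicity or divisibility is assumed, and elementary subquotients are allowed. This extends the Toms--Winter equivalence of dimension and comparison to all separable nuclear $C^*$-algebras. It follows that the Cuntz semigroup of a nuclear $C^*$-algebra determines whether its nuclear dimension is finite. As an application, we remove the quasidiagonality hypothesis from the theorem of Brown, Tikuisis and Zelenberg on Cuntz--Pimsner algebras.
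\end{abstract}

\maketitle

\section{Introduction}

Finite nuclear dimension \cite{WZ} is the regularity hypothesis behind the classification of simple nuclear $C^*$-algebras, and much work has gone into deciding which algebras satisfy it. The usual method is to build approximations by hand, from Rokhlin towers \cite{HWZ} or from the ideal structure \cite{EFS}. Brown, Tikuisis and Zelenberg \cite{BTZ} carried the first approach over to $C^*$-correspondences. Their approximations pass through long chains of extensions, which they could control only under a quasidiagonality hypothesis.

For simple algebras there is now an intrinsic test. The Toms--Winter conjecture has been completed in \cite{Thiel,EHSSTW} and in \cite{OA1}: a separable, simple, nuclear, non-elementary $C^*$-algebra has finite nuclear dimension exactly when it has strict comparison. There is also a nonsimple version. Strict comparison and a divisibility condition together make a separable nuclear algebra $\mathcal Z$-stable \cite{OA1}, and hence of nuclear dimension at most one \cite{OA2}.

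These results go through $\mathcal Z$-stability, so they exclude every algebra with an elementary subquotient. They do not apply to commutative algebras, to the Cuntz--Toeplitz algebras, or to the $C^*$-algebra of any amenable group. Strict comparison is also the wrong condition there, since it fails for $C(S^4)$. Robert \cite{Rob} found a necessary condition which holds in general, called $n$-comparison. We give a condition which is both necessary and sufficient.

Say that $A$ has \emph{$\alpha$-comparison} if $a\precsim b$ whenever $a,b\in(A\otimes\K)_+$ satisfy $\alpha\,d_\tau(a)\le d_\tau(b)$ for all lower semicontinuous extended traces $\tau$.

\begin{thm}\label{Main}
A separable $C^*$-algebra has finite nuclear dimension if and only if it is nuclear and has $\alpha$-comparison for some $\alpha\in\mathbb N$.
\end{thm}

Each of the two constants is bounded in terms of the other (Theorems \ref{main_thm} and \ref{converse}). We have not tried to make the bounds sharp.

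\begin{cor}[Corollaries \ref{invariance} and \ref{robertcor}]
Let $A$ be separable and nuclear. Whether $\dn(A)$ is finite depends only on the Cuntz semigroup of $A$. If no quotient of $A\otimes\K$ contains an infinite projection, then $\dn(A)<\infty$ if and only if $A$ has $n$-comparison in Robert's sense for some $n$.
\end{cor}

The quantitative form of Theorem \ref{Main} also shows that the quasidiagonality hypothesis of \cite{BTZ} can be dropped (Corollary \ref{pimsner}).

To prove sufficiency, we split the unit of the central sequence algebra into two parts. The first lives near the representations in which given elements have bounded rank, and is handled by classical dimension theory. The second is close to a sum of three order zero images of units of large matrix algebras. To these we apply the estimate $\dn(A\otimes\mathcal Z)\le1$ of \cite{OA2}, which is the only recent preprint result that our proofs use.

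The treatment of the second part follows the pattern of Matui and Sato \cite{MS}: a tracially large matrix cone is completed by excision, in the manner of \cite{RW}. In the nonsimple setting this is carried out in \cite{OA1}, which also shrinks two supports to make cross terms small (see also \cite{OA3}). That argument assumes divisibility, which is false here. Its replacements are Proposition \ref{shrink} and Lemma \ref{greedy}. For necessity we use a Gaussian tensor as in \cite{OA2}, modified to allow for characters.

Section \ref{prelim} collects background, and Section \ref{comparison} gives the basic properties of $\alpha$-comparison. Sufficiency is proved in Section \ref{heavy} and necessity in Section \ref{necessity}. Section \ref{applications} contains the applications.

\section{Preliminaries}\label{prelim}

\subsection{Notation and terminology}
We write $\id a$ for the closed ideal generated by $a$. For $a\ge0$, $\her(a)$ is the hereditary subalgebra it generates and $p_a$ is its support projection in the bidual. We write $a\prec b$ if $b$ is a positive contraction with $ba=a$. The function $f_\delta$ is $0$ on $[0,\delta/2]$, $1$ on $[\delta,\infty)$, and linear in between.

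Let $T(A)$ be the set of lower semicontinuous traces $A_+\to[0,\infty]$, extended to $A\otimes\K$. Let $T_1(A)$ be the compact set of traces of norm at most one. Put $\hat a(\tau)=d_\tau(a)=\lim_n\tau(a^{1/n})$ for $\tau\in T(A)$. For exact $A$, the $d_\tau$ are all the functionals on the Cuntz semigroup \cite{ERS}.

Two standard facts are used without comment. If $a\precsim b$ and $g\ge0$ vanishes near $0$, then $g(a)=t^*t$ with $tt^*\in\her(b)$. If $0\le a\in\id b$ and $\e>0$, then $(a-\e)_+\precsim(b-\delta)_+\otimes1_R$ for some $\delta>0$ and $R$.

For $q\in\her(b)_+$ put $b\ominus_\delta q=(\delta-q)_+\,b\,(\delta-q)_+\in\her(b)$. This element is orthogonal to $(q-\delta)_+$, it Cuntz-dominates every element of $\her(b)_+$ orthogonal to $q$, and
\begin{equation}\label{subtract}
b\precsim q\oplus(b\ominus_\delta q).
\end{equation}

\subsection{Ultrapowers}
Fix a free ultrafilter $\omega$. By \emph{saturation} we mean Kirchberg's $\e$-test \cite[Lemma 3.1]{KR14}. It applies to countably many conditions on countably many bounded variables in an ultraproduct, each condition saying that the $\omega$-limit of a function of the coordinates is zero. If every finite set of the conditions has arbitrarily good approximate solutions, then there is an exact solution. The next lemma is essentially in \cite[Section 1]{Kir}.

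\begin{lem}\label{transfer}
Let $S\subset B_\omega$ be a separable $C^*$-subalgebra, $C\subset S$ a hereditary subalgebra, and $v\in B_\omega\cap C'$ a contraction. There is a contraction $\tilde v\in B_\omega\cap S'$ with $\tilde vc=vc$ for $c\in C$. If $v^2=0$, we can take $\tilde v^2=0$.
\end{lem}

\begin{proof}
Since $CSC\subset C$, the formula $V(ac\xi)=acv\xi$ defines a contractive right module map on the closed span of $SCB_\omega$. It commutes with $S$. Let $(u_n)$ be a quasicentral approximate unit for the ideal of $S$ generated by $C$. Then $\|[V(u_n),a]\|\le\|[u_n,a]\|$ for $a\in S$, $V(u_n)c\to vc$, and $V(u_n)^2=V^2(u_n^2)$. Apply saturation.
\end{proof}

\subsection{Order zero maps and nuclear dimension}
A \emph{cone} is a c.p.c.\ order zero map $w$ defined on some $M_k$, and $w(1)$ is its \emph{weight}. We use the functional calculus for order zero maps \cite{WZ0}, and the fact that such maps lift from quotients when the domain is finite dimensional.

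\begin{lem}\label{merge}
If $w,w'$ are cones on $M_k$ with commuting ranges, there is a cone $w''\colon M_k\to C^*(w,w')$ with $1-w''(1)=(1-w(1))(1-w'(1))$.
\end{lem}

\begin{proof}
In the universal case, $C^*(1,w,w')$ consists of the $f\in C([0,1]^2,M_k\otimes M_k)$ with $f(s,0)\in M_k\otimes1$ and $f(0,t)\in1\otimes M_k$. Take a unitary path $(u_r)_{r\in[0,1]}$ from $1$ to the flip, and put $w''(e)(s,t)=(s+t-st)\operatorname{Ad}u_{t/(s+t)}(e\otimes1)$.
\end{proof}

\begin{definition}
Let $B$ be unital, $F\subset B$ finite and $\e>0$. An element $h\in B$ is \emph{$(F,\e,N)$-decomposable} if there are finite dimensional algebras $K_1,\dots,K_N$, c.p.c.\ maps $\psi_l\colon B\to K_l$ and c.p.c.\ order zero maps $\varphi_l\colon K_l\to B$ such that $\|\sum_l\varphi_l\psi_l(a)-ha\|<\e$ for $a\in F$. An element $(h_n)\in B_\omega$ is \emph{$N$-decomposable} if, for all $F$ and $\e$, $\omega$-most $h_n$ are $(F,\e,N)$-decomposable.
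\end{definition}

\begin{lem}\label{orthsum}
A finite sum of pairwise orthogonal, $N$-decomposable positive contractions in $B_\omega$ is $N$-decomposable.
\end{lem}

\begin{proof}
Choose orthogonal positive representatives. It is enough to move an $(F,\e,N)$-decomposition of a positive contraction $h\in B$ into $\her(h)$, with an error that tends to zero with $\e$. Assume $1\in F$, and let $q_l$ be the spectral projection of $\psi_l(1)$ for $[\sqrt\e,1]$. Compressing by $q_l$ changes $\psi_l$ by at most $2\e^{1/4}$, and $\varphi_l(q_l)\le\e^{-1/2}(h+\e)$. Thus $f_\e(h)$ is almost a unit for $\varphi_l(q_l)$. As in \cite[Proposition 2.5]{WZ}, \cite[Lemma 3.6]{KW} perturbs $\varphi_l|_{q_lK_lq_l}$ to an order zero map into $\her(h)$, with an error independent of $K_l$.
\end{proof}

We will need the following theorem.

\begin{thm}[{\cite[Theorem 1.3]{OA2}}]\label{Zdim}
If $A$ is separable and nuclear, then $\dn(A\otimes\mathcal Z)\le1$. In particular $\dn(A\otimes M_{p^\infty})\le1$ for every prime $p$.
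\end{thm}

Let $d(A)$ be the supremum of $\dim X$ over the compact spaces $X$ for which $C(X)$ is a quotient of a hereditary subalgebra of $A$. Put $d(A)=0$ if there are none. By \cite[Section 2]{WZ}, $d(A)\le\dn(A)$. For an ideal $I$ of a separable algebra $A$, the countable sum theorem gives
\begin{equation}\label{dext}
d(A)=\max\{d(I),d(A/I)\}.
\end{equation}
Winter \cite{Win} showed that the decomposition rank of a separable subhomogeneous algebra is the largest dimension of its spaces of irreducible representations of a fixed size. Since homogeneous algebras are locally trivial,
\begin{equation}\label{subhom}
\dn(A)=d(A)\quad\text{if $A$ is separable and subhomogeneous.}
\end{equation}

\section{Comparison up to a constant}\label{comparison}

Here is the comparison property that we use.

\begin{definition}
Let $\alpha\in\mathbb N$. A $C^*$-algebra $A$ has \emph{$\alpha$-comparison} if $\alpha\hat a\le\hat b$ implies $a\precsim b$, for all $a,b\in(A\otimes\K)_+$.
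\end{definition}

\begin{rem}
For exact algebras, and up to a change of constant, this is the $\alpha$-comparison of Kirchberg and R\o rdam \cite{KR14}. It is then a property of the Cuntz semigroup.
\end{rem}

\begin{lem}\label{permanence}
Let $A$ be separable with $\alpha$-comparison. Then hereditary subalgebras and quotients of $A$ have $\alpha$-comparison, while $\tilde A$ and $A_\omega$ have $2\alpha$-comparison.
\end{lem}

\begin{proof}
For hereditary subalgebras, restrict traces. For $A/I$, lift $a$ and $b$, and add to the lift of $b$ a strictly positive element of $I\otimes\K$ as a direct summand.

Let $2\alpha\hat a\le\hat b$ in $\tilde A\otimes\K$, and let $\e>0$. Lifting from the quotient $\K$, choose a cone $w\colon M_2\to\her(b)$ such that the image of $w(e_{11})$ is a projection of the same rank as the image of $(a-\e)_+$. Put $p=(w(e_{11})-\frac12)_+$. Then $(a-\e)_+\le r^*pr+c$ for some $r$ and some positive $c\in\her(a)\cap(A\otimes\K)$. The element $b_1=b\ominus_{1/2}w(e_{11})$ dominates $w(e_{22})$, so \eqref{subtract} gives $\hat b\le2\hat b_1$. Hence $\alpha\hat c\le\hat b_1$. Let $b_2$ be strictly positive in $\her(b_1)\cap(A\otimes\K)$. Using the minimal extensions of traces to $\tilde A$, we get $\alpha\hat c\le\hat b_2$ on $T(A)$. So $c\precsim b_1$, and $(a-\e)_+\precsim p+b_1\precsim b$.

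Let $2\alpha\hat a\le\hat b$ in $A_\omega\otimes\K$, which is hereditary in $(A\otimes\K)_\omega$, and let $\e>0$. It suffices to find $\delta>0$ such that, for $\omega$-most $n$,
\[\alpha\,d_\tau((a_n-\e)_+)\le d_\tau((b_n-\delta)_+)\quad\text{for all }\tau\in T(A).\]
If there is none, then after rescaling we get $\delta_n\to_\omega0$ and traces $\tau_n$ with $d_{\tau_n}((a_n-\e)_+)\ge1$ and $d_{\tau_n}((b_n-\delta_n)_+)\le\alpha$. The limit trace $\tau(c)=\sup_{t>0}\lim_\omega\tau_n((c_n-t)_+)$ (see \cite{APRT}) has $d_\tau(a)\ge1$ and $d_\tau(b)\le\alpha$. This is a contradiction.
\end{proof}

\begin{lem}\label{dbound}
If $A$ is separable with $\alpha$-comparison, then $d(A)\le2\alpha+1$.
\end{lem}

\begin{proof}
We may assume $A=C(X)$. Let $g\colon X\to\mathbb C^{\alpha+1}$ be continuous and $\e>0$. The matrix function $1-f_\e(|g|)gg^*/|g|^2$ has rank at least $\alpha$ everywhere, so it Cuntz-dominates $1_A$. This gives a continuous unit vector field $v$ which is orthogonal to $g$ where $|g|\ge\e$. Then $g+2\e v$ has no zeros. So every map $X\to\mathbb R^{2\alpha+2}$ can be perturbed to miss $0$, and $\dim X\le2\alpha+1$.
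\end{proof}

The next lemma lets us work with bounded traces, at the cost of small errors.

\begin{lem}\label{tracial}
Let $H$ have $\alpha$-comparison, and let $a,b\in H_+$ and $\eta>0$.
\begin{enumerate}
\item If $\tau(a)\le\tau(b)+\eta$ on $T_1(H)$, there is $0\le a'\le a$ with $\tau(a')\le\tau(b)$ on $T(H)$ and $\tau(a-a')\le2\eta$ on $T_1(H)$.
\item If $2\alpha\hat a\le\hat b$ on $T_1(H)$, there is a contraction $r\in\overline{bH}$ with $\tau(a(1-r^*r))\le\eta$ on $T_1(H)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\tau(a)\le\tau(b+\eta1)$ for all $\tau\in T(\tilde H)$. By \cite[Theorem 1]{Rob09}, there is a norm convergent decomposition $(a-\eta)_+=\sum r_i^*r_i$ with $\sum r_ir_i^*\le b+\eta$. Take $a'=\sum r_i^*b(b+\eta)^{-1}r_i$.

(2) Let $\kappa>0$. By Dini's theorem there is a positive contraction $b'\in\her(b)$ with $\tau(f_\kappa(a))\le\tau(b')/(2\alpha)+\kappa$ on $T_1(H)$. Apply (1) to get $a'\le f_\kappa(a)$. Then $\alpha\,d_\tau((a'-\frac12)_+)\le d_\tau(b)$ on $T(H)$, so there is $r\in\overline{bH}$ with $r^*r=3(a'-\frac23)_+$. As $1-r^*r\le3(1-a')$, we get $\tau(a(1-r^*r))\le3\kappa+6\kappa\|a\|$.
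\end{proof}

\section{From comparison to nuclear dimension}\label{heavy}

Throughout this section $B$ is unital, separable and nuclear, $E=B_\omega$ and $D=E\cap B'$. We assume that $B$ and $E$ both have $\alpha$-comparison, and we put $d=d(B)$. Fix a countable set $\mathcal P$ of pairs $b\prec b'$ of positive contractions in $B$ with the following property: for each $a\in B_+$ and $\e>0$, some pair has $(a-\e)_+\in\id b$ and $b'\in\id a$.

\subsection{Infinitesimal elements}

\begin{definition}
For $z,b\in E_+$, write $z\lhd b$ if there are $\delta>0$ and $t_1,t_2,\ldots\in E$ with $t_i^*t_j=\delta_{ij}z$ and $f_\delta(b)t_i=t_i$.
\end{definition}

\begin{lem}\label{thin}
Let all the elements below be in $E_+$.
\begin{enumerate}
\item $z\lhd b$ if and only if, for some $\delta>0$, every $\tau\in T(E)$ with $d_\tau((b-\delta)_+)<\infty$ vanishes on $z$. Hence if $z,z'\lhd b$, $z''\in\id{z+z'}$ and $b\in\id{b'}$, then $z''\lhd b'$.
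\item If $z\lhd b_1+\dots+b_m$, then $z=z_1+\dots+z_m$ with $z_j\lhd b_j$.
\item If $z\lhd b$ and $z\lhd b'$, there is a positive contraction $y\in\her(b)$ with $z\lhd y$, $y\lhd b$ and $y\lhd b'$. For some $\delta>0$ there is also a contraction $v\in\her((b-\delta)_+)$ with $v^2=0$ and $z\lhd v^*v$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The condition is clearly necessary. If it holds, then $\alpha$-comparison gives $z\otimes1_K\precsim(b-\delta)_+$ for all $K$, and saturation gives the $t_i$.

(2) Assume $\|z\|\le1$. There is $\delta>0$ with $z\otimes1_K\precsim\bigoplus_j(b_j-\delta)_+$ for all $K$. For $i\le K$ choose $t_{ji}\in\overline{(b_j-\delta)_+E}$ with $\sum_jt_{ji}^*t_{ji'}=\delta_{ii'}(z-1/K)_+$, and put $z_j=K^{-1}\sum_it_{ji}^*t_{ji}$. Then $\sum_jz_j=(z-1/K)_+$, and $K\tau(z_j)\le d_\tau((b_j-\delta)_+)$ on $T(E)$. So $(b_j-\delta)_+$ Cuntz-dominates $\lfloor\sqrt K/\alpha\rfloor$ copies of $(z_j-K^{-1/2})_+$. Let $K\to\infty$ and apply saturation.

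(3) Let $t_i$ and $\delta$ witness $z\lhd b$. An approximate unit of $\her(\sum2^{-i}t_it_i^*)$ lies in $\id z$. So its terms are $\lhd b$ and $\lhd b'$, with fixed cut-offs. Saturation gives $y\prec f_\delta(b)$ with $y\lhd b$, $y\lhd b'$ and $yt_i=t_i$ for all $i$. If $s_i$ witness $y\lhd b$, take $v=s_2s_1^*$.
\end{proof}

Next we show that two hereditary subalgebras can be made almost orthogonal without losing room for infinitesimal elements. For $T\in E$, $b\in E_+$ and $\eta>0$, put
\[\ker_\eta(T,b)=b\big(b(\eta^2-T^*T)b\big)_+b\in\her(b).\]
Its support $p$ satisfies $\|Tp\|\le\eta$. It is nonzero in a representation $\pi$ as soon as $\|\pi(T)\xi\|<\eta$ for some unit vector $\xi$ in the closed range of $\pi(b)$.

\begin{prop}\label{shrink}
Let $z_1\lhd b_1$, $z_2\lhd b_2$, $X\in E$ and $\eta>0$. There are $b_i'\in\her(b_i)_+$ with $z_i\lhd b_i'$ and $\|p_{b_1'}Xp_{b_2'}\|\le\eta$.
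\end{prop}

\begin{proof}
We may assume $\|X\|\le1$, and it is enough to obtain the bound $3\eta$. We write $b^\flat=(b-\delta)_+$ and $b^\sharp=f_\delta(b)$, so that $b^\flat\prec b^\sharp$. Here $\delta$ is always so small that the relations $z\lhd b$ in use also hold for $b^\flat$. Membership in ideals is tested in irreducible representations.

\emph{Case 1: $z_1\lhd b_2$.} Choose $y\in\her(b_1)$ with $z_1\lhd y\lhd b_2$. Put $R=\ker_\eta(y^\sharp X,b_2)$ and $e=b_2^\sharp$. In $E/\id R$ we have $b_2\precsim y$, and so $b_2\oplus b_2\precsim b_2^\flat$. Hence this quotient contains $x_1,x_2$ with $x_i^*x_j=\delta_{ij}e$ and $ex_i=x_i$. Then $s=x_1+(1-e)^{1/2}$ is an isometry, and $1-ss^*$ is a projection in $\her(e)$ which fixes $x_2$. Lift it to a positive contraction $p\in\her(b_2)$. Modulo $\id R$, $p$ is a projection and $b_2^\flat\in\id p$.

Put $Y=pX^*y^\flat$ and $L=\ker_\eta(pX^*,y^\flat)$. Then $y^\flat\in\id{L+YY^*}$, so $z_1=z'+z''$ with $z'\lhd L$ and $z''\lhd YY^*$. Choose a square-zero contraction $v\in\her((YY^*)^\flat)$ with $z''\lhd k:=v^*v$. Since $k\in\her((YY^*)^\flat)$, we can write $k^\flat=pX^*u$ with $u\in y^\flat E$. Put
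\[T=(1-k^\sharp)pX^*,\qquad a=\ker_{2\eta}(T,y^\flat).\]
As $Tu=0$ and $\|Tp_L\|\le\eta$, the ideal $\id a$ contains $k^\flat$ and $L$. Thus $z_1\lhd a$. Set $b_1'=a^\flat$ and $b_2'=\ker_{3\eta}(a^\sharp X,b_2)$.

It remains to show that $b_2^\flat\in\id{b_2'}$. Work in an irreducible representation with $b_2^\flat\ne0$. If $R\neq0$, a unit vector $\xi$ in its range has $\|a^\sharp X\xi\|=\|a^\sharp y^\sharp X\xi\|\le\eta$. If $R=0$, then $p$ is a nonzero projection. There is then a unit vector with $p\xi=\xi$ and $k^\sharp\xi=0$: if $v\ne0$, take $\xi$ in the range of $v$. For it, $\|a^\sharp X\xi\|=\|a^\sharp T^*\xi\|\le2\eta$. In both cases $b_2'\ne0$.

\emph{Case 2: the general case.} Put $e_i=b_i^\sharp$, $Y=e_1Xe_2$ and $\theta=\eta/300$. Put $a=2f_{2\theta}(|Y|)-1$ and $g=1-a^2$. We first perturb $a$ to remove its kernel, as far as $z_2$ is concerned. Choose $y$ with $z_2\lhd y\lhd b_2^\flat$. Lemma \ref{thin}(3) gives two orthogonal elements of $\her(b_2^\flat)$, with $y\lhd$ each of them. Applying Case 1 to these and to the operator $a$, we get $t_1,t_2$ with
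\[t_i^*t_j=\delta_{ij}y^\sharp,\qquad e_2t_i=t_i,\qquad\|t_2^*at_1\|\le\tfrac1{100}.\]
Let $P$ and $\Lambda$ be the positive and negative parts of
\[a'=a+\tfrac1{10}\,g(t_1t_2^*+t_2t_1^*)g.\]
Both $a'+1$ and $P$ lie in $\her((|Y|-\theta)_+)$, and both $a'-1$ and $\Lambda$ lie in $\her((2\theta-|Y|)_+)$. So we can define
\[L=e_2\Lambda(\Lambda e_2^2\Lambda-10^{-4})_+,\qquad Q=e_1Y|Y|^{-2}P.\]
Then $\|e_1Xp_{LL^*}\|\le100\|Y\Lambda\|\le220\theta<\eta$. Also $Q^*Xe_2=P$, so $Q^*XL=0$ and $P\in\id Q$.

We claim that $y^\flat\in\id{LL^*+QQ^*}$. Suppose that $L=Q=0$ but $y^\flat\neq0$ in some representation. Then $P=0$ and $\|\Lambda e_2\|\le0.01$. Take a unit vector with $y^\sharp\zeta=\zeta$, and put $\xi_i=t_i\zeta$. These are orthonormal and $\|a'\xi_i\|\le0.01$. So $\|\xi_i-g\xi_i\|\le\|a\xi_i\|\le0.11$. This gives $|\langle a'\xi_1,\xi_2\rangle|\ge0.1\cdot0.78-0.01>0.01$, a contradiction.

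By the claim, $z_2=z'+z''$ with $z'\lhd\ell:=LL^*$ and $z''\lhd QQ^*$. The ideal generated by $K=\ker_\eta(\ell^\sharp X^*,b_1)$ contains $b_1^\flat$ and $Q$, so $z_1+z''\lhd K$. Also $z''\lhd b_2$. Case 1, with the two sides exchanged, gives $k_1\in\her(K)$ and $k_2\in\her(b_2)$ with $z_1\lhd k_1$, $z''\lhd k_2$ and $\|p_{k_1}Xp_{k_2}\|\le\eta$. We also have $\|p_{k_1}Xp_{\ell^\flat}\|\le\eta$. Set $b_1'=k_1^\flat$ and $b_2'=\ker_{2\eta}(k_1^\sharp X,b_2)$. The ideal $\id{b_2'}$ contains $k_2$ and $\ell^\flat$, so $z_2\lhd b_2'$.
\end{proof}

\begin{lem}\label{copies}
Let $S\subset E$ be a separable unital subalgebra, and let $z_m\lhd s_m$ with $s_m\in S_+$ for $m\in\mathbb N$. There are $t_{m,i}\in E$ $(i\in\mathbb N)$, numbers $\delta_m>0$ and c.p.\ maps $\rho_m\colon S\to E$ such that
\[t_{m,i}^*at_{m',i'}=\delta_{mm'}\delta_{ii'}\rho_m(a)\quad(a\in S),\qquad\rho_m(1)=z_m,\qquad f_{\delta_m}(s_m)t_{m,i}=t_{m,i}.\]
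\end{lem}

\begin{proof}
Fix $\delta_m$ with $z_m\lhd(s_m-2\delta_m)_+$. We take $\rho_m(a)=t_{m,1}^*at_{m,1}$. By saturation it is enough to satisfy the relations approximately, for finitely many indices and for $a$ in a finite set $F$ of self-adjoint elements containing $1$ and the relevant $f_{\delta_m}(s_m)$.

Let $\e>0$, and let $\phi$ be a pure state of $S$ with $\phi(f_{\delta_m}(s_m))=1$. By excision \cite{AAP} there is $b\in S_+$ with $\phi(b)>0$ and $\|p_b(a-\phi(a))p_b\|<\e$ for $a\in F$. Together these $b$ generate an ideal containing $(s_m-\delta_m)_+$. So finitely many of them, say $b_{m,j}$ with states $\phi_{m,j}$, generate an ideal containing $(s_m-2\delta_m)_+$. Write $z_m=\sum_jz_{m,j}$ with $z_{m,j}\lhd b_{m,j}$.

Take one copy of this relation for each $i$. Apply Proposition \ref{shrink} successively to each pair of distinct triples $(m,j,i)$ and each $X\in F$. We obtain $t_{m,j,i}\in\overline{b_{m,j}E}$ with $t_{m,j,i}^*t_{m,j,i}=z_{m,j}$, and with all cross terms as small as we like. Put $t_{m,i}=\sum_jt_{m,j,i}$. Up to cross terms, $t_{m,i}^*at_{m,i}$ is within $\e\|z_m\|$ of $\sum_j\phi_{m,j}(a)z_{m,j}$, which does not depend on $i$. Taking $a=1$ and $a=f_{\delta_m}(s_m)$ gives the last two relations.
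\end{proof}

\begin{cor}\label{SI}
\leavevmode
\begin{enumerate}
\item In the setting of Lemma \ref{copies}, for each $k$ there is a cone $w\colon M_k\to E\cap S'$ with $z_m\lhd w(1)s_m$ for all $m$.
\item Let $x$ and $y\prec y'$ be positive contractions in $D$ with $xb\lhd yb'$ for all $(b,b')\in\mathcal P$. Then there is $v\in D$ with $v^*v=x$ and $y'v=v$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Reindex $i$ by $\{1,\dots,k\}\times\mathbb N$, and let $\mathcal M$ be the closed span of the sets $St_{m,i}E$. The relations give a unital action of $M_k$ on this Hilbert module, commuting with $S$. Thus $S$ and $M_k$ act as commuting multipliers of $\K(\mathcal M)=\overline{\operatorname{span}}\,\mathcal M\mathcal M^*\subset E$. Multiply $M_k$ by a quasicentral approximate unit commuting with $M_k$, and apply saturation. This gives a cone $w$ in $E\cap S'$ with $w(1)t_{m,i}=t_{m,i}$. The $t_{m,i}$ then witness $z_m\lhd w(1)s_m$.

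(2) Enumerate $\mathcal P$ as $(b_m,b_m')$, and apply the lemma with $S=C^*(B,y)$, $z_m=xb_m$ and $s_m=yb_m'$. Let $\mathcal V$ be the linear span of the sets $Bt_{m,i}E$. Note that $y'v=v$ for $v\in\mathcal V$. The maps $B\ni a\mapsto v^*av$, for $v\in\mathcal V$, form an operator convex cone $\mathcal C$; to add two of them, use disjoint sets of indices $i$. We have $\rho_m(b_m')\ge\frac12\delta_mxb_m$. By the choice of $\mathcal P$, it follows that $xa$ lies in the ideal generated by $\{\rho(a):\rho\in\mathcal C\}$ for each $a\in B_+$.

For a separable nuclear domain, this ideal condition puts the map $a\mapsto xa$ in the point-norm closure of $\mathcal C$ (\cite[Proposition 4.2]{KR05}, \cite[Theorem 2.5]{Gabe}). Saturation gives $v\in E$ with $y'v=v$ and $v^*av=xa$ for all $a\in B$. Expanding $(av-va)^*(av-va)$ shows that $v\in D$.
\end{proof}

\subsection{Tracially large cones}

\begin{definition}
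For positive contractions $c,s\in E$, write $c\Subset s$ if $c\prec s$ and the following holds for all $r\in\mathbb N$ and $\e>0$. For $\omega$-most $n$, every irreducible representation $\pi$ of $B$ with $\|\pi(c_n)\|>\e$ satisfies $\rank\pi((s_n-1+\e)_+)\ge r$.
\end{definition}

Suppose that $c\Subset s$, and let $r_n\to_\omega\infty$ and $\e_n\to_\omega0$ slowly enough. Let $H_n$ be the intersection of the kernels of the irreducible representations of $\her((s_n-1+\e_n)_+)$ of dimension less than $r_n$. Then $H_n$ is hereditary in $B$ and has no irreducible representation of dimension less than $r_n$. The hereditary subalgebra $U=\prod_\omega H_n$ of $E$ contains $c$, and $s$ acts as a unit on it.

Let $\mathcal T$ be the set of traces $\lim_\omega\tau_n$ on $U$ with $\tau_n\in T_1(H_n)$, extended to states on the forced unitization $\tilde U$. In the next three lemmas, inequalities involving $\tau$, or its Schatten norms $\|\cdot\|_p$, are meant to hold for every $\tau\in\mathcal T$.

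We will truncate an element $v$ at a level $R$, by replacing $|v|$ with $\min(|v|,R)$ in its polar decomposition. This moves $v$ by at most $\|v\|_4^2/R$ in $\|\cdot\|_2$, and $v^*v$ by at most $\|v\|_4^4/R^2$ in $\|\cdot\|_1$. It does not increase $\|[v,a]\|_2$ for self-adjoint $a$, because it applies a $1$-Lipschitz function to $\left(\begin{smallmatrix}0&v^*\\v&0\end{smallmatrix}\right)$.

\begin{lem}\label{greedy}
Let $x,y\in U_+$ and $\eta>0$ satisfy $\tau(x)\le\tau(y)+\eta$. Let $X\subset\tilde U$ be finite, $e\in\tilde U_+$ and $\e>0$. There is $v\in\overline{yUx}$ such that $|\tau(va)|\le\e$ for $a\in X$, $|\tau(v^2e)|\le\e$, and
\[|\tau(v^*ve)-\tau(xe)|\le10\eta\|e\|+\e,\qquad\|v\|_4^2\le\|x\|_2+8\|y\|_2+\e.\]
\end{lem}

\begin{proof}
Replace $x,y$ by $(x-\eta)_+,(y-\eta)_+$. It is enough to find $v$ in $H=H_n$ for $\omega$-most $n$, with the estimates holding on $T_1(H)$, since we can then truncate at a level independent of $n$. We drop the index $n$. We have $\tau(x)\le\tau(y)+3\eta$ on $T_1(H)$. Lemma \ref{tracial}(1) gives $x''\le x$ with $\tau(x'')\le\tau(y)$ and $\tau(x-x'')\le6\eta$.

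Put $m=|X|+7$ and fix an integer $K>4\|y\|(m+2\alpha)/\eta$. Let $J$ be the ideal of $H$ generated by the $t\in H_+$ with $t\otimes1_K\precsim(y-\eta)_+$. By Glimm's lemma, $(y-\eta)_+$ has rank less than $K$ in every irreducible representation of $H/J$. So an extremal tracial state of $H/J$ either vanishes on $(y-\eta)_+$ or comes from a matrix algebra, of size at least $r_n$. For $\omega$-most $n$, it follows that $\tau(x'')\le\eta+K\|y\|/r_n<2\eta$ for all $\tau\in T_1(H)$ vanishing on $J$. By Dini's theorem, cutting $x''$ by an approximate unit of $J$ gives a finite sum $x'=\sum_jx_j\le x''$ of positive elements with
\[\tau(x-x')\le9\eta,\qquad d_\tau(x_j)\le\tau(y)/(K\eta).\]

Let $\kappa>0$ be small. We choose $v_j=r_jx_j^{1/2}$ successively, with contractions $r_j\in\overline{yH}$. At step $j$ put
\[V=\sum_{i<j}v_i,\qquad M_j=V^*V+\sum_{i\ge j}x_i,\qquad\rho=(2y-VV^*)_+,\]
\[Z=X\cup\{V^*,\,eV^*,\,e,\,eV,\,Ve,\,V^*y,\,M_jV^*\}.\]
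We require
\begin{equation}\label{step}
r_j\in\overline{\rho H},\qquad\tau(x_j-v_j^*v_j)\le\kappa,\qquad\|x_j^{1/2}br_j\|\le\kappa\quad(b\in Z).
\end{equation}
The last condition gives $|\tau(v_jb)|\le\kappa\,d_\tau(x_j)$.

To see that the step is possible, note that the earlier steps give $\tau(VV^*)\le\frac32\tau(y)$ if $\kappa$ is small. Hence $\tau(\rho)\ge\tau(y)/2$, and so $d_\tau(\rho)\ge(m+2\alpha)d_\tau(x_j)$. Put $q=\sum_{b\in Z}b^*x_jb$ and $N=\ker_\kappa(q^{1/2},\rho)$. Then $d_\tau(N)\ge d_\tau(\rho)-d_\tau(q)\ge2\alpha\,d_\tau(x_j)$. Lemma \ref{tracial}(2) gives $r_j\in\overline{NH}$ satisfying \eqref{step}.

Put $v=\sum_jv_j$. The number of steps and all operator norms are bounded independently of $\kappa$. Write $o(1)$ for terms that tend to zero with $\kappa$, uniformly in $\tau$. By \eqref{step}, the numbers $\tau(va)$, $\tau(v^2e)$ and $\tau(v^*ve)-\tau(x'e)$ are $o(1)$. Next, $M_{j+1}-M_j=V^*v_j+v_j^*V+(v_j^*v_j-x_j)$, and $v_j^*VV^*v_j\le2v_j^*yv_j$ because $v_j\in\overline{\rho H}$. Therefore
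\[\tau(M_{j+1}^2)-\tau(M_j^2)=\tau\big((V^*v_j+v_j^*V)^2\big)+o(1)\le8\tau(v_j^*yv_j)+o(1).\]
Summing over $j$,
\[\|v\|_4^4\le\|x\|_2^2+8\tau(v^*yv)+o(1)\le\|x\|_2^2+8\|y\|_2\|v\|_4^2+o(1).\]
This gives the last estimate.
\end{proof}

We now use nuclearity to make such elements almost central. Let $C\subset U$ be a separable nuclear subalgebra containing $c$.

\begin{lem}\label{clt}
Let $F\subset\tilde C$ be a finite set of self-adjoint contractions, and let $\e>0$. There are a finite set $G\subset\tilde C_+$ and $\eta>0$ with the following property. If $x,y\in(U\cap C')_+$ satisfy $\|x\|_2,\|y\|_2\le1$ and $\tau(xg)\le\tau(yg)+\eta$ for $g\in G$, then there is $v\in\overline{yUx}$ with $\|v\|_4\le7$ and
\[\|[v,a]\|_2,\ |\tau(va)|,\ |\tau(v^2c)|,\ |\tau(v^*vc)-\tau(xc)|\le\e\qquad(a\in F).\]
\end{lem}

\begin{proof}
Let $\varphi\colon K\to\tilde C$ be c.p.c.\ order zero with $K$ finite dimensional, and let $k_a\in K$ be self-adjoint contractions. Using order zero functional calculus, put $\varphi^+=f_{1/2}(\varphi)$, $\varphi^-=(2\varphi-1)_+$ and
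\[\Delta=1-\varphi^-(1)+\sum_{a\in F}(a-\varphi^+(k_a))^4.\]
Let $\e'>0$. Every tracial state $\sigma$ of $\tilde C$ generates a hyperfinite von Neumann algebra, so some choice has $\sigma(\Delta)<\e'$ \cite[Lemma 1.1]{HKW}. By the Hahn--Banach theorem, as in \cite{HKW}, there are finitely many choices $\varphi_l$ and convex weights $\lambda_l$ with $\sigma(\sum_l\lambda_l\Delta_l)<\e'$ for all $\sigma$. Let $G$ consist of the elements $\varphi_l^-(e_{11})$, one for each matrix summand of each $K_l$.

Fix $l$ and a summand, with corresponding $g\in G$. The map
\[\iota(u)=\sum_i\varphi_l^+(e_{i1})u\varphi_l^+(e_{1i})\]
is a $*$-homomorphism on $\overline{gUg}$ whose range commutes with $\varphi_l^+(K_l)$. We have $\tau(\iota(u)a)=\tau(ua^\circ)$, where $a^\circ=\sum_i\varphi_l^+(e_{1i})a\varphi_l^+(e_{i1})$. Apply Lemma \ref{greedy} to $xg$ and $yg$ with $e=c^\circ$, then apply $\iota$, and add over the summands. If $\eta$ is small, depending only on the $K_l$ and $\e'$, we get $v_l\in\overline{yUx}$ commuting with $\varphi_l^+(K_l)$ such that
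\[\|v_l\|_4^2\le10,\qquad|\tau(v_l^2c)|\le\e',\qquad|\tau(v_l^*v_lc)-\tau(x\varphi_l^-(1)c)|\le\e'.\]
Moreover, we can make $\tau(v_lb)$ as small as we like for $b$ in any given finite set.

Choose the $v_l$ successively, so that the cross terms below and the numbers $\tau(v_la)$ are negligible. Put $v=\sum_l\lambda_l^{1/2}v_l$. If $\tau(V^*VV^*u)=0$, H\"older's inequality gives $\|V+u\|_4^2\le\|V\|_4^2+4\|u\|_4^2$. So we can arrange $\|v\|_4^2\le41$. Up to negligible terms,
\[\|[v,a]\|_2^2=\sum_l\lambda_l\|[v_l,a]\|_2^2\le40\sum_l\lambda_l\tau(\Delta_l)^{1/2}\le40\sqrt{\e'}.\]
In the same way $|\tau(v^2c)|\le\e'$ and $|\tau(v^*vc)-\tau(xc)|\le\e'+\sqrt{\e'}$, up to negligible terms. Take $\e'$ small.
\end{proof}

\begin{lem}\label{fraction}
For each $\beta>0$ there is $\gamma>0$, depending only on $\beta$, and a square-zero contraction $v\in U\cap C'$ such that $\tau(v^*vc)\ge\gamma$ whenever $\tau(c)\ge\beta$.
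\end{lem}

\begin{proof}
Let $J=\{u\in U:\tau(u^*u)=0\text{ for all }\tau\in\mathcal T\}$. The map $U\cap C'\to(U/J)\cap C'$ is onto, by the usual argument with a quasicentral approximate unit and saturation \cite[Section 4]{KR14}.

Choose a positive contraction $e\in U$ acting as a unit on $C$, and apply Lemma \ref{clt} with $x=y=e$. Take real parts, truncate at a level $R$, apply saturation over $(F,\e)$, and lift. We get a self-adjoint $h\in U\cap C'$ with
\[\|h\|_4\le7,\qquad\tau(h^2c)\ge\tau(c)/4-7^4/R^2,\qquad|\tau(hg)|\le49\|g\|/R\quad(g\in\tilde C_+).\]
Suppose $\tau(c)\ge\beta$ and $R$ is large. H\"older's inequality gives $\tau(|h|c)\ge\gamma_0:=(\beta/5)^{3/2}/49$, and hence $\tau(h_+c)\ge\gamma_0/3$.

Now fix $F$ and a small $\e$. If $R$ is large, the orthogonal elements $x=h_+/7$ and $y=h_-/7$ satisfy the hypotheses of Lemma \ref{clt}. The resulting $v$ has $v^2=0$, and $\tau(v^*vc)\ge\gamma_0/22$ whenever $\tau(c)\ge\beta$. Truncate $v$ at a level $R_0$ with $7^4/R_0^2\le\gamma_0/44$, and divide by $R_0$. Apply saturation over $(F,\e)$, and lift to a square-zero contraction in $U\cap C'$. We can take $\gamma=\gamma_0/(44R_0^2)$.
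\end{proof}

\begin{prop}\label{large}
Let $S\subset E$ be a separable, unital, nuclear subalgebra, and let $c_m\Subset s_m$ with $c_m\in S$ for $m\in\mathbb N$. For each $j$ there is a cone $w\colon M_{2^j}\to E\cap S'$ with $(1-w(1))c_m\lhd s_m$ for all $m$.
\end{prop}

\begin{proof}
Fix $\beta>0$ and one pair $c\Subset s$, with its $U$ and $\mathcal T$. Apply Lemma \ref{fraction} with $C=S\cap U$, and then Lemma \ref{transfer}. This gives a cone $w_1\colon M_2\to E\cap S'$ with $\tau(w_1(1)c)\ge\gamma$ whenever $\tau(c)\ge\beta$. The algebra $C^*(S,w_1)$ is nuclear, so we can repeat the argument with this algebra and with $(1-w_1(1))c$ in place of $c$. After more than $1/\gamma$ steps we have commuting cones with $\tau(c\prod_i(1-w_i(1)))\le\beta$ on $\mathcal T$.

Continue with finitely many other pairs, and merge all the cones by Lemma \ref{merge}. Then take the product of $j$ commuting cones obtained in this way. This gives a cone $w\colon M_{2^j}\to E\cap S'$ such that, for each of finitely many pairs, $z=(1-w(1))c$ satisfies $\tau(z)\le j\beta$ on $\mathcal T$.

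Let $K\in\mathbb N$ and $\e>0$. If $\beta$ is small, then $\alpha K\,d_\tau((z_n-\e)_+)\le\|\tau\|$ for all $\tau\in T(H_n)$ and $\omega$-most $n$. The right side is the rank of a strictly positive element of $H_n$. So $U$ contains $t_1,\dots,t_K$ with $t_i^*t_{i'}=\delta_{ii'}(z-2\e)_+$, and $st_i=t_i$. Saturation finishes the proof.
\end{proof}

\subsection{Representations of bounded rank}

We use the following consequence of Arveson's Radon--Nikodym theorem. If a unital inclusion is a sum $\sum_l\varphi_l\psi_l$ of c.p.\ maps, then
\begin{equation}\label{RN}
\varphi_l\psi_l(a)=\varphi_l\psi_l(1)\,a=a\,\varphi_l\psi_l(1).
\end{equation}
When $\varphi_l$ has order zero, multiply by functions of $\varphi_l(1)$ and take adjoints. This shows that \eqref{RN} also holds with $\varphi_l$ replaced by $f_\delta(\varphi_l)$ or by its supporting homomorphism.

\begin{lem}\label{AF}
Let $P$ be unital, separable and subhomogeneous, with $\dn(P)\le d$.
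\begin{enumerate}
\item $\dn(P_\omega\cap P')\le d$.
\item Let $C(Y)\subset P$ be a unital subalgebra, $(Y_\sigma)$ a finite open cover of $Y$, and $\e>0$. There are positive $h_{l,\sigma}\in P_\omega$, for $0\le l\le d$, which are pairwise orthogonal for fixed $l$ and satisfy $1-\e\le\sum h_{l,\sigma}\le1$. Moreover $h_{l,\sigma}g=0$ whenever $g\in C(Y)$ vanishes on $Y_\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C\subset P_\omega$ be separable and unital. An ultraproduct of approximations for $P$ writes its inclusion as $\sum_{l=0}^d\varphi_l\psi_l$. Here $\psi_l\colon C\to K_l$ is c.p.c., and $\varphi_l\colon K_l\to P_\omega$ is c.p.c.\ order zero and may be taken injective. The matrix sizes involved are bounded, so $K_l$ is a finite sum of algebras $C(\Omega,M_r)$ with $\Omega$ totally disconnected.

For a unital subalgebra $C_1\subset C$, let $G_l$ be generated by the products $z\psi_l(a)$ with $a\in C_1$ and $z$ central in $K_l$. This is a field of finite dimensional algebras over a totally disconnected space, so $\dn(G_l)=0$. Let $\pi$ be the supporting homomorphism of $\varphi_l$, and put $k=\pi\psi_l(1)$. By \eqref{RN}, $\pi\psi_l(a)=ka=ak$, so $\varphi_l(z)k$ commutes with $C$ and
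\[\varphi_l(z\psi_l(a_1)\cdots\psi_l(a_j))=\varphi_l(z)k^ja_1\cdots a_j.\]
For (1), take a separable $C_1\subset P_\omega\cap P'$ and $C=C^*(P,C_1)$. The formula shows that $\varphi_l(G_l)\subset P_\omega\cap P'$, as required.

For (2), take $C_1=C=C(Y)$. Then $G_l=C_0(\Omega_l)$ with $\Omega_l$ totally disconnected, and $\psi_l$ has order zero. So $\psi_l(g)=\psi_l(1)\cdot(g\circ y_l)$ for a continuous map $y_l\colon\Omega_l\to Y$. Cover the compact set $\{\psi_l(1)\ge\e/(d+1)\}$ by disjoint compact open sets $\Omega_{l,\sigma}\subset y_l^{-1}(Y_\sigma)$. Put $h_{l,\sigma}=\varphi_l(\psi_l(1)1_{\Omega_{l,\sigma}})$.
\end{proof}

For $b\in B_+$ and $r\in\mathbb N$, the irreducible representations $\pi$ with $\rank\pi(b)\le r$ form a closed set. Let $I(b,r)$ be the intersection of their kernels.

\begin{lem}\label{zone}
Let $b_1,\dots,b_p\in B_+$, $r\in\mathbb N$ and $I_i=I(b_i,r)$. There are $h_{l,\sigma}\in D_+$, for $0\le l\le d$ and $\sigma\subset\{1,\dots,p\}$, such that
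\begin{enumerate}
\item $h_{l,\sigma}h_{l,\sigma'}=0$ for $\sigma\ne\sigma'$, and $h:=\sum h_{l,\sigma}\le1$;
\item $h_{l,\sigma}I_i=0$ for $i\in\sigma$, and $h_{l,\sigma}\in(I_i)_\omega$ for $i\notin\sigma$;
\item $(1-h)b_i\in(I_i)_\omega$ for all $i$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S_i$ be the image of $\her(b_i)$ in $B/I_i$. It is subhomogeneous, so $\dn(\tilde S_i)\le d$ by \eqref{subhom}. Put $J_i=\{x\in D:xb_i\in(I_i)_\omega\}$. Central sequences of $B/I_i$ lift to $B$, by means of a quasicentral approximate unit. Together with Lemma \ref{transfer}, this shows that $D/J_i$ is the quotient of $(S_i)_\omega\cap S_i'$ by the annihilator of $S_i$. Thus $D/J_i$ is subhomogeneous, and Lemma \ref{AF}(1) gives $\dn(D/J_i)\le d$.

Choose commuting positive contractions $u_i\in D\cap(I_i)_\omega$, with $u_i$ acting as a unit on $I_i$. Put $J=\bigcap J_i$. By \cite[Proposition 2.6]{WZ} and an inductive limit, there is a separable unital $P\subset D/J$ which contains the images of the $u_i$, and whose image in each $D/J_i$ has nuclear dimension at most $d$. By \eqref{dext} and \eqref{subhom}, $\dn(P)\le d$.

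Apply Lemma \ref{AF}(2) to the joint spectrum of the $u_i$ in $P$, with
\[Y_\sigma=\{u_i<\tfrac23\text{ for }i\in\sigma,\ u_i>\tfrac13\text{ for }i\notin\sigma\}.\]
Pass to representatives in $P$, lift them to $D$, and compress by $(1-e)^{1/2}$ for $e$ in a quasicentral approximate unit of $J$. This gives arbitrarily good approximate solutions in $D$ of (1), (3) and
\[h_{l,\sigma}(u_i-\tfrac23)_+=0\quad(i\in\sigma),\qquad h_{l,\sigma}(1-f_{1/3}(u_i))=0\quad(i\notin\sigma).\]
Saturation gives an exact solution, and the last two relations imply (2).
\end{proof}

Removing a region of bounded rank can leave behind a piece of small rank. For this reason we use a nested family of regions, with rapidly growing rank bounds.

\begin{prop}\label{layers}
For each $M\in\mathbb N$ there are positive contractions $t_1\prec t_2\prec\dots\prec t_M$ in $D$ such that, with $t_0=0$,
\begin{enumerate}
\item each $t_m-t_{m-1}$ is $(d+1)^2(d+2)$-decomposable;
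\item $(1-t_{m+1})b\Subset(1-t_m)b'$ for $(b,b')\in\mathcal P$ and $1\le m<M$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a finite set $F\subset B$, $\e>0$, $r\in\mathbb N$ and pairs $(b_i,b_i')\in\mathcal P$ for $i\le p$. It suffices to find positive contractions $t_m\in B$ with the following properties. They almost commute with $F$ and almost satisfy $t_mt_{m-1}=t_{m-1}$. Their differences are $(F,\e,(d+1)^2(d+2))$-decomposable. Finally, for irreducible $\pi$,
\begin{equation}\label{fat}
\|\pi((1-t_{m+1})b_i)\|\ge\e\ \Longrightarrow\ \rank\pi\big((b_i'^{1/2}(1-t_m)b_i'^{1/2}-1+\e)_+\big)\ge r.
\end{equation}

For $\sigma\subset\{1,\dots,p\}$ let $B_\sigma$ be the ideal of $B$ generated by $\{b_i:i\in\sigma\}$. It has a quasicentral approximate unit in the algebraic ideal generated by these elements. From it choose $k_{m,\sigma}$, successively in $m$. We ask that $k_{m,\sigma}$ almost commute with $F$ and with all $k_{m-1,\sigma'}$. We also ask that it be almost a unit for the $b_i$ with $i\in\sigma$, and for the $k_{m-1,\sigma'}$ with $\sigma'\subset\sigma$. There is an integer $C\ge1$ such that
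\[\rank\pi(k_{m,\sigma})\le C\max_{i\in\sigma}\rank\pi(b_i)\quad\text{for all $m$, $\sigma$ and $\pi$.}\]
Put $r_1=1$, $r_{m+1}=r+2^pCr_m$ and $I_{i,m}=I(b_i,r_m)$. Let $h^m_{l,\sigma}$ and $h^m$ be given by Lemma \ref{zone} for $r_m$, and set
\[t_m=\sum_{l,\sigma}h^m_{l,\sigma}k_{m,\sigma}.\]
We will evaluate $t_m$ at an index $n_m$, choosing $n_M$ first and $n_1$ last. So we compute in the ultrapower of $B$ for the iterated limit $\lim_{n_M\to\omega}\cdots\lim_{n_1\to\omega}$.

In this algebra the $h$'s at different levels commute. For $i\in\sigma'$, the element $h^{m-1}_{l',\sigma'}$ annihilates every sequence in $I_{i,m}$ indexed by $n_m$, since $I_{i,m}\subset I_{i,m-1}$. Hence $h^m_{l,\sigma}h^{m-1}_{l',\sigma'}=0$ unless $\sigma'\subset\sigma$, and $(1-h^m)h^{m-1}_{l',\sigma'}B_{\sigma'}=0$. It follows that
\[\|(1-t_m)t_{m-1}\|\le\max_{\sigma'\subset\sigma}\|(1-k_{m,\sigma})k_{m-1,\sigma'}\|,\]
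which is small.

Add the term $h^{m-1}_{d+1,\emptyset}=1-h^{m-1}$, where $h^0=0$. For $a\in F$, the element $(t_m-t_{m-1})a$ is then close to
\[\sum h^m_{l,\sigma}h^{m-1}_{l',\sigma'}\;y_{\sigma\sigma'}^*\,a\,y_{\sigma\sigma'},\qquad y_{\sigma\sigma'}=k_{m,\sigma}^{1/2}(1-k_{m-1,\sigma'})^{1/2}\in B_\sigma.\]
Multiplication by $h^m_{l,\sigma}h^{m-1}_{l',\sigma'}$ is an order zero map which factors through $B/\sum_{i\in\sigma}I_{i,m}$. The image of $B_\sigma$ in this quotient has a full subhomogeneous hereditary subalgebra, so its nuclear dimension is at most $d$. For fixed $(l,l')$, these order zero maps have orthogonal ranges. This gives the required decomposition, with $(d+1)\cdot(d+1)(d+2)$ terms.

It remains to arrange \eqref{fat}. By Lemma \ref{zone}, $(1-t_{m+1})b_i$ is within $\e/2$ of $I_{i,m+1}$ for $\omega$-most $n_{m+1}$. Fix such an index. The representations $\pi$ on the left of \eqref{fat} form a compact set, and each of them has $\rank\pi(b_i)>r_{m+1}$. For such a $\pi$ put $\sigma_\pi=\{j:\rank\pi(b_j)\le r_m\}$. By the choice of $r_{m+1}$, the range of $\pi(b_i)$ contains an $r$-dimensional subspace $L$ killed by all $\pi(k_{m,\sigma})$ with $\sigma\subset\sigma_\pi$. For $j\notin\sigma_\pi$ choose a positive contraction $u_j\in I_{j,m}$ such that $\pi(u_j)$ is almost the identity on $L$. Put
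\[a_\pi=(1-b_i')+\sum_{\sigma\subset\sigma_\pi}k_{m,\sigma}+\sum_{j\notin\sigma_\pi}(1-u_j)\in B.\]
Then $(\e/2-a_\pi)_+$ has rank at least $r$ at $\pi$, and hence on a neighbourhood of $\pi$. Lemma \ref{zone}(2) gives $\sum_l\sum_{\sigma\ni j}h^m_{l,\sigma}\le1-u_j$, and so $1-(1-t_m)b_i'\le a_\pi$ in $E$. Finitely many of the neighbourhoods cover the compact set. Thus \eqref{fat} holds for $\omega$-most $n_m$.
\end{proof}

\subsection{Proof of the main theorem}

We can now prove that the condition in Theorem \ref{Main} is sufficient.

\begin{thm}\label{main_thm}
Let $A$ be a separable nuclear $C^*$-algebra with $\alpha$-comparison. Then $d=d(A)$ is at most $2\alpha+1$, and
\[\dn(A)\le2(d+1)^2(d+2)+5.\]
\end{thm}

\begin{proof}
The first claim is Lemma \ref{dbound}. Put $B=\tilde A$. Then $d(B)=d$, and by Lemma \ref{permanence} the standing assumptions of this section hold with $4\alpha$. Fix $M\ge3$, and take $t_1,\dots,t_M$ from Proposition \ref{layers}. Put $t=M^{-1}\sum_mt_m$. This is a combination of the elements $t_m-t_{m-1}$ with coefficients in $[0,1]$, and those with $m$ of the same parity are orthogonal. By Lemma \ref{orthsum}, $t$ is $2(d+1)^2(d+2)$-decomposable.

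Let $g=1-t$. Let $k_0$ be a power of $2$, and choose $q\ge1$ such that $qk_0+1$ is a power of $3$. We will show that $g$ is within $2/M$ of a sum of three weights of cones in $D$, defined on $M_{k_0}$, $M_{qk_0+1}$ and $M_{qk_0+1}$.

This suffices. By Theorem \ref{Zdim}, if $k$ is a large power of $2$ or $3$, the inclusion $B\to B\otimes M_k$ has an approximation with two order zero maps, on a given finite set and to a given accuracy. A cone $w\colon M_k\to D$ induces the order zero map $a\otimes e\mapsto aw(e)$ on $B\otimes M_k$. So each weight costs two order zero maps, and we obtain $2(d+1)^2(d+2)+6$ in all, with an error that is small when $M$ and $k_0$ are large.

Put $g_m=1-t_m$, $g_{M+1}=0$ and $\ell_m=g_m-g_{m+1}$. Then $g_{m+1}\prec g_m$ and
\[g=\frac1M\sum_mg_m=\sum_m\frac mM\,\ell_m.\]
Let $k_1\ge qM$ be a power of $2$, and let $S=C^*(B,t_1,\dots,t_M)$, which is nuclear. Proposition \ref{large} gives a cone $w_0\colon M_{k_0}\otimes M_{k_1}\to E\cap S'$ with
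\[(1-w_0(1))g_mb\lhd g_{m-1}b'\qquad(2\le m\le M,\ (b,b')\in\mathcal P).\]
Apply Corollary \ref{SI}(1) to these relations and the algebra $C^*(S,w_0)$. Merge the resulting cone with $w_0$, by Lemma \ref{merge}. We get a cone $w$ in $E\cap S'$ with
\begin{equation}\label{room}
(1-w(1))g_mb\lhd w(1)g_{m-1}b'.
\end{equation}
By saturation there is a cone $W$ in $E\cap S'$ with $W(e)w(1)=w(e)$ for all $e$. Then $1-W(1)$ is orthogonal to $w(1)$. For $3\le m\le M$ put
\[x_m=\frac{m-2}M\,\ell_m(1-W(1)).\]
The sum of the $x_m$ is within $2/M$ of $g(1-W(1))$.

Choose disjoint $q$-element sets $Q_m\subset\{1,\dots,k_1\}$ and points $j_m\in Q_m$. Put $e_m=e_{11}\otimes e_{j_mj_m}$. By \eqref{room}, Corollary \ref{SI}(2) applies to $x_m$ and to $w(e_m)g_{m-1}\prec W(e_m)g_{m-2}$. It gives $v_m\in D$ with
\[v_m^*v_m=x_m,\qquad W(e_m)v_m=v_m=g_{m-2}v_m.\]
For $i\le k_0$ and $j\in Q_m$ put $u_{m,i,j}=W(e_{i1}\otimes e_{jj_m})v_m$. These $qk_0$ elements, together with $x_m^{1/2}$, have pairwise orthogonal ranges and the same absolute value $x_m^{1/2}$. So
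\[o_m=x_m+\sum_{i,j}u_{m,i,j}u_{m,i,j}^*\]
is the weight of a cone on $M_{qk_0+1}$. The $o_m$ with $m$ even are pairwise orthogonal, and so are those with $m$ odd. This gives two of the three weights.

The third is
\[o=gW(1)-\sum_{m,i,j}u_{m,i,j}u_{m,i,j}^*.\]
The range of $u_{m,i,j}$ is fixed by $g_1,\dots,g_{m-2}$ and by $W(e_{ii}\otimes e_{jj})$, and $\|x_m\|\le(m-2)/M$. Hence $u_{m,i,j}u_{m,i,j}^*\le gW(e_{ii}\otimes e_{jj})$, so $0\le o\le W(1)$. Also $o$ commutes with the image of $M_{k_0}\otimes1$ under the supporting homomorphism of $W$. So $o$ is the weight of a cone on $M_{k_0}$ in $D$. Finally $o+\sum o_m=gW(1)+\sum x_m$, which is within $2/M$ of $g$.
\end{proof}

\section{From nuclear dimension to comparison}\label{necessity}

Robert \cite{Rob} proved that $\dn(A)\le n$ implies $n$-comparison. For exact $A$, $n$-comparison gives the following statement for positive elements of $A\otimes\K$:
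\begin{equation}\label{ncomp}
2\hat a\le\hat b_j\ \text{ for }j=0,\dots,n\quad\Longrightarrow\quad a\precsim b_0\oplus\dots\oplus b_n.
\end{equation}
To deduce $\alpha$-comparison we must split $b$ into $n+1$ large orthogonal pieces. The only obstacle comes from unital quotients of $\her(b)$ without traces. We start with the Gaussian tensor of \cite{OA2}, and include a proof.

\begin{lem}\label{gauss}
For each $m$ there are $N$ and a real multilinear form $\Phi$ on $(\mathbb R^{m+1})^N$ with the following property. If $p_j,q_j\in\{1\}\times[0,1]^m$ and $\|p_j-q_j\|\ge\frac14$ for all $j\le N$, then $\Phi$ takes a value $>1$ and a value $<-1$ on $\prod_j\{p_j,q_j\}$.
\end{lem}

\begin{proof}
It suffices to treat the normalized vectors, for which $|\langle p_j,q_j\rangle|\le\rho$ for some $\rho=\rho(m)<1$. Let $N=s^2$, and give $\Phi$ independent standard Gaussian coefficients. Divide the indices into $s$ blocks of length $s$. Choose $s^5$ words in the letters $p,q$ which are constant on blocks. The corresponding values of $\Phi$ have covariance matrix within $s^5\rho^s$ of the identity. Comparing densities, for large $s$ the probability that they are all $\le2$, or all $\ge-2$, is at most $e^{-cs^5}$, with $c>0$ fixed.

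With probability at least $\frac12$, the coefficient vector has norm at most $R=2(m+1)^{N/2}$. The space of configurations $(p_j,q_j)_j$ has a $(NR)^{-1}$-net of size $e^{O(s^4)}$. For large $s$, a union bound gives $\Phi$ of norm at most $R$ which takes values $>2$ and $<-2$ at each point of the net. This $\Phi$ works.
\end{proof}

\begin{lem}\label{signs}
Let $C$ be unital and separable, with $\dn(C)\le n$ and no finite dimensional representations. For $y\in C_+$ and $\e>0$ there is a self-adjoint $\theta\in C$ such that $\theta_-$ is full and $(y-\e)_+\in\id{(y\theta y)_+}$.
\end{lem}

\begin{proof}
\emph{Step 1: central square-zero elements.} Take a sequence of approximations $\sum_{i=0}^n\varphi_i\psi_i$ converging to the identity. We suppress the sequence index. Put $\delta=1/(4n+4)$ and $\varphi_i^+=f_\delta(\varphi_i)$. Let $G_i$ be the commutant of the range of $\varphi_i^+$ in $\her((\varphi_i(1)-\delta)_+)$. It is isomorphic to a direct sum of hereditary subalgebras of $C$, one for each matrix summand, and likewise in every quotient. Let $J_i$ be the commutator ideal of $G_i$.

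A simple quotient of $C$ is not elementary, so $J_i$ and $G_i$ have the same image in it. Every primitive ideal lies in a maximal ideal, and the spectrum of $C$ is compact. So there are positive contractions $z_i\in J_i$ such that $z=\sum_iz_i\varphi_i^+\psi_i(1)$ has norm $>\frac12$ in every irreducible representation of $C$.

The algebra $J_i$ has no characters and has nuclear dimension at most $n$. So it has approximations in which all matrix summands have size at least two \cite[Proposition 3.4]{WZ}. Hence, up to an arbitrarily small error, $z_i$ is dominated by $\sum(u^*u+uu^*)$ for $2n+2$ square-zero contractions $u\in J_i$. By \eqref{RN}, the elements $u\,\varphi_i^+\psi_i(1)$ define square-zero elements of $C_\omega\cap C'$. The ideal they generate contains $z$. Rescale them by functional calculus and pass to representatives. We get central sequences of square-zero contractions $v_1,\dots,v_m$ such that, at $\omega$-most indices, $\max_l\|\pi(v_l)\|^2\ge\frac34$ for all irreducible $\pi$.

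Put $e=\sum_l4(v_l^*v_l-\frac12)_+$. If $a\in C$ has norm $>\frac12$ in every irreducible representation, then so does $ea$ at $\omega$-most indices. Indeed $(|a^*|-t)_+$ is full for some $t>\frac12$. In any ultraproduct of irreducible representations, $e$ has norm at least one and commutes with $C$, and a nonzero element commuting with $C$ cannot annihilate a full element of $C$.

Let $N$ and $\Phi$ be as in Lemma \ref{gauss}. Choosing $N$ indices successively, we get tuples $(v_l^{(j)})_l$ in $C$, for $j\le N$, which almost $*$-commute with each other and with $y$. Moreover $e^{(N)}\cdots e^{(1)}$ has norm $>\frac12$ in every irreducible representation.

\emph{Step 2: the element $\theta$.} Put $a_0=1$, $a_l=v_l^*v_l$, $\lambda=1+\sum|\Phi_{l_1\dots l_N}|$ and
\[\chi=\Big(1-2N\lambda\sum_lf_{1/2}(v_l^*v_l+v_lv_l^*)\Big)_+,\qquad\theta=\operatorname{Re}\sum\Phi_{l_1\dots l_N}a^{(1)}_{l_1}\cdots a^{(N)}_{l_N}+\lambda\sum_j\chi^{(j)}.\]
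Suppose first that the tuples and $y$ commute exactly, and consider an irreducible representation of the algebra they generate. Then $y$ is a scalar and each tuple generates a factor. So states on the algebras generated by the separate tuples have a product state.

If some tuple has all $\|v_l\|^2\le\frac14$, then its $\chi$ is $1$, and $\theta\ge1$. Otherwise choose in each tuple a $v_l$ of largest norm. Choose a state at which $v_l^*v_l$ attains its norm, and one at which $v_lv_l^*$ does. Their values on $(a_0,\dots,a_m)$ are vectors $p_j,q_j$ as in Lemma \ref{gauss}. So in all cases $\theta$ has a spectral value $\ge1$. If every $e^{(j)}$ is nonzero, the chosen states are $1$ on $f_{1/2}(v_l^*v_l+v_lv_l^*)$, and hence at most $1/(2N\lambda)$ on $\chi$. Then $\theta$ also has a spectral value $\le-\frac12$.

Now suppose that the lemma fails however small the commutators are. Take an ultraproduct of irreducible representations witnessing this. In it the commutation is exact and $e^{(N)}\cdots e^{(1)}\ne0$. Either $\theta\ge0$, or else $\|y\|\ge\e$ and $y\theta y\le0$. Both contradict the previous paragraph.
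\end{proof}

The next result completes the proof of Theorem \ref{Main}.

\begin{thm}\label{converse}
For each $n$ there is $\alpha$ such that every separable $C^*$-algebra $A$ with $\dn(A)\le n$ has $\alpha$-comparison.
\end{thm}

\begin{proof}
We may assume that $A$ is stable. Let $K\in\mathbb N$ and $L=3(n+1)^2K$. We claim that if $L\hat a\le\hat b$ and $a_1=(a-\e)_+$, then $\her(b)$ contains orthogonal positive elements $b_0,b_1$ with $K\hat a_1\le\hat b_0,\hat b_1$. Applying this $n$ times, and then \eqref{ncomp}, proves the theorem.

Put $a_j=(a-\e/j)_+$. Suppose that $2k\hat a_{j+1}\le\hat c$. By \eqref{ncomp}, a cut-down of $a_{j+1}\otimes1_k$ has the form $\sum_{l=0}^nt_l^*t_l$ with $t_lt_l^*\in\her(c)$. Putting $q=\sum_lt_lt_l^*$, we get $q\in\her(c)$ and $\delta>0$ with
\begin{equation}\label{move}
a_j\otimes1_k\precsim(q-2\delta)_+\otimes1_{n+1},\qquad\hat q\le(n+1)k\,\hat a_{j+1}.
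\end{equation}

First apply \eqref{move} with $c=b$, $k=1$ and $j=3$. Put $y=(q-\delta)_+$, and let $I$ be the ideal of $\her(b)$ generated by $b\ominus_\delta q$. If $C=\her(b)/I$ is nonzero, then it is unital and $q$ is invertible in it. It has no tracial state, since $\hat q\le\frac{n+1}L\hat b$. Take $\theta\in C$ from Lemma \ref{signs}, for $y$ and $\delta$. Let $p\in\her(y)$ be the sum of a positive lift of $(y\theta y)_+$ and a strictly positive element of $I\cap\her(y)$. If $C=0$, take $p=y$. In both cases $(y-\delta)_+\in\id p$, and so $a_3\in\id p$.

The element $p$ is not invertible in any nonzero quotient of $\her(b)$. For in such a quotient $y$ would be invertible, so $I$ would vanish, and $\theta$ would be positive and invertible. This contradicts the fullness of $\theta_-$.

Choose $\eta>0$ such that $a_2$ is dominated by finitely many copies of $(p-\eta)_+$. By the last paragraph, $b'=b\ominus_\eta p$ is full in $\her(b)$. So if $\hat b'$ is finite at a trace, then so is $\hat a_4$. By \eqref{subtract}, $L\hat a_4\le(n+1)\hat a_4+\hat b'$, and we may therefore subtract to get $(L-n-1)\hat a_4\le\hat b'$.

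Now apply \eqref{move} with $c=b'$, $k=(n+1)K$ and $j=1$, obtaining $q'$ and $\delta'$. Put $b_0=(q'-\delta')_+$ and $b_1=b\ominus_{\delta'}q'$. Then $K\hat a_1\le\hat b_0$. Also $b_1$ dominates $(p-\eta)_+$, so $\hat a_2$ is finite wherever $\hat b_1$ is. Subtracting as before, $\hat b_1\ge(L-(n+1)^2K)\hat a_2\ge K\hat a_1$.
\end{proof}

\section{Cuntz semigroups and Cuntz--Pimsner algebras}\label{applications}

\begin{cor}\label{invariance}
Let $A$ and $B$ be separable and nuclear. Suppose that $\mathrm{Cu}(A)\cong\mathrm{Cu}(B)$, or that $A_\omega\cong B_\omega$. Then $\dn(A)<\infty$ if and only if $\dn(B)<\infty$.
\end{cor}

\begin{proof}
For exact algebras $\alpha$-comparison depends only on the Cuntz semigroup. It passes to ultrapowers, with a larger constant, by Lemma \ref{permanence}. It passes from $A_\omega$ to $A$ because traces restrict and Cuntz subequivalence is an approximate relation.
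\end{proof}

\begin{cor}\label{robertcor}
Let $A$ be separable and nuclear, and suppose that no quotient of $A\otimes\K$ contains an infinite projection. Then $\dn(A)<\infty$ if and only if $A$ has $n$-comparison in Robert's sense for some $n$.
\end{cor}

\begin{proof}
Necessity is Robert's theorem. Conversely, a unital exact algebra without tracial states is not stably finite. So $C=0$ in the proof of Theorem \ref{converse}, and that proof then uses only \eqref{ncomp}. Hence $A$ has $\alpha$-comparison, and Theorem \ref{main_thm} applies.
\end{proof}

We have not been able to remove the finiteness hypothesis from this corollary.

\begin{question}
Does Robert's $n$-comparison imply $\alpha$-comparison for every separable nuclear $C^*$-algebra?
\end{question}

We return to correspondences. Let $\mathcal H$ be a countably generated correspondence over a separable, unital, nuclear algebra $A$. The Toeplitz--Pimsner algebra $\mathcal T(\mathcal H)$ and the Cuntz--Pimsner algebra $\mathcal O(\mathcal H)$ are nuclear. So by Theorem \ref{Main}, each has finite nuclear dimension exactly when it has $\alpha$-comparison for some $\alpha$. In the presence of Rokhlin towers we get the statement that was expected in \cite{BTZ}, with a larger bound.

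\begin{cor}\label{pimsner}
Suppose that $\dn(A)\le n$. Then
\[\dn(\mathcal O(\mathcal H))\le\dn(\mathcal T(\mathcal H))<\big(4(n+1)^2(n+2)+12\big)(\dim_{\mathrm{Rok}}(\mathcal H)+1)\]
whenever $\dim_{\mathrm{Rok}}(\mathcal H)$ is finite. If in addition $A$ is simple and satisfies the UCT, then $\mathcal O(\mathcal H)$ is classifiable.
\end{cor}

\begin{proof}
The proof of \cite[Theorem 1.1]{BTZ} approximately factors $\mathcal T(\mathcal H)$ through algebras $D_p(\mathcal H)$ on the truncated Fock spaces $\mathcal F_p(\mathcal H)$, using $2(\dim_{\mathrm{Rok}}(\mathcal H)+1)$ order zero maps. Quasidiagonality is used only to bound $\dn(D_p(\mathcal H))$ uniformly in $p$ \cite[Lemma 4.1]{BTZ}.

The algebra $D_p(\mathcal H)$ has a finite composition series whose factors are quotients of the algebras $\K(\mathcal F_j(\mathcal H))$. These have nuclear dimension at most $n$. So $\dn(D_p(\mathcal H))<\infty$ by \cite[Proposition 2.9]{WZ}, and $d(D_p(\mathcal H))\le n$ by \eqref{dext}. Theorems \ref{converse} and \ref{main_thm} give $\dn(D_p(\mathcal H))\le2(n+1)^2(n+2)+5$. Simplicity and the UCT are proved in \cite[Section 6]{BTZ} without quasidiagonality.
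\end{proof}

\end{document}
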